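\documentclass[12pt,notitlepage]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{main}{Main Theorem}
\newtheorem{thm}[main]{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem*{mrt}{The MR Theorem}
\newtheorem*{dprm}{The DPRM Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\biggy}{\mathbf{Big}_{\N,2}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title{Undecidable Prefixes Without Large Integral Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rojas proved that either the largest positive integral point on a plane
curve is uncomputable, or a geometrically defined special case of the
Diophantine prefix $\exists\exists\forall\exists$ is undecidable. We show
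in a few lines that the second alternative always holds. We also give short
proofs of his two companion theorems, on the generic decidability of
$\exists\forall\exists$ and $\exists\exists\forall\exists$, with no use of
Siegel's Theorem and no genus computations. As a supplement, we prove that
$\exists\forall\exists$ is undecidable in general. This gives a second proof
of the first result, using only smooth irreducible $3$-folds and starting
directly from Hilbert's Tenth Problem.
\end{abstract}

\maketitle

\section{Introduction}

We give elementary proofs of the three main theorems of Rojas
\cite{roj}, and strengthen the first. Throughout, $\N$ is the set of
{\bf positive} integers, and quantifiers in Diophantine sentences range over
$\N$. The sentences in question are
\[ \exists v\,\forall x\,\exists y\ \ f(v,x,y)=0
\qquad\text{and}\qquad
\exists u\,\exists v\,\forall x\,\exists y\ \ f(u,v,x,y)=0, \]
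where $f$ has integer coefficients. A prefix is {\bf decidable} on a class
of polynomials if some algorithm, given any $f$ in the class, returns the
truth value of the corresponding sentence. We write $S_f$ for the complex
zero set of $f$, and $a$ for the parameter $v$ or $(u,v)$.

\begin{dfn}\label{dfn:basic}
For $g\in\Z[x,y]$, let $\biggy(g)\in\N\cup\{0,\infty\}$ be the supremum of
the coordinates of the zeros of $g$ in $\N^2$, taken to be $0$ if there are
none. A surface $S\subseteq S_f$ is a {\bf genus zero bundle} over a curve
$C$ in the parameter space if $(a,x,y)\mapsto a$ maps $S$ to $C$, and the
fibers are curves, each having a component of geometric genus zero.
\end{dfn}

\noindent
Degenerate fibers are discussed in section \ref{sec:back}. Rojas's first
theorem asserts that statements (1) and (2) below cannot both hold. We
identify one that fails.

\begin{main}
Consider the following statements:
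\begin{enumerate}
\item $\biggy$ is computable.
\item The prefix $\exists\exists\forall\exists$ is decidable on the class
$\mathcal B$ of those $f$ for which $S_f$ contains a genus zero bundle over
a curve having infinitely many points in $\N^2$.
\end{enumerate}
Statement {\rm (2)} is {\bf false}, whether or not {\rm (1)} is true.
Moreover, the problem in {\rm (2)} includes Hilbert's Tenth Problem over
$\N$ in three variables.
\end{main}

The proof in \cite{roj} assumes both statements and builds an algorithm for
arbitrary $f$. It uses Siegel's Theorem on integral points, an effective
description of the genus zero members of a family of curves (via factor
types, blow-ups and Hurwitz' formula), irreducible decomposition, and a
decision procedure for $\forall\exists$. The resulting algorithm contradicts
the following theorem of Matiyasevich and Robinson.

\begin{mrt}[\cite{mr74}; see also \cite{jones}]
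The prefix $\exists\exists\forall\exists$ is undecidable on $\Z[u,v,x,y]$.
\end{mrt}

Our proof keeps only this last step. Multiplying any $f$ by $y+1$ puts it in
$\mathcal B$ and does not change its zeros in $\N^4$.

In \cite{roj}, the machinery just listed also yields two positive results.

\begin{main}
The prefix $\exists\forall\exists$ is generically decidable: it is decidable
on the class of those $f$ for which no irreducible component of $S_f$ is a
genus zero bundle over the $v$-axis.
\end{main}

\begin{main}
The prefix $\exists\exists\forall\exists$ is generically decidable: it is
decidable on the class of those $f$ for which $S_f$ contains no genus zero
bundle over a curve in the $(u,v)$-plane.
\end{main}

Rojas later placed a generic case of $\exists\forall\exists$ in
$\mathbf{coNP}$, again by way of Siegel's Theorem and genera \cite{cag}. We
avoid both. Instead of asking which fibers of $S_f$ have a component of genus
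zero, we ask which fibers contain the {\bf graph of a polynomial} $y=p(x)$.
Equations for this condition are obtained by comparing coefficients.

One may wonder whether our proof of Main Theorem 1 depends on allowing $S_f$
to be reducible, and whether the hypothesis of Main Theorem 2 can be dropped.
The following supplement answers both questions negatively.

\begin{thm}\label{thm:eae}
No algorithm decides, for $W\in\Z[v,x]$, whether
$\exists v\,\forall x\ W(v,x)>0$. Thus $\exists\forall\exists$ is
undecidable, already for polynomials of the form $y-W(v,x)$.
\end{thm}

\noindent
This implies the MR Theorem, and its proof uses only the negative solution
of Hilbert's Tenth Problem. The analogue with {\bf two} existential variables
is implicit in \cite{mr74}, and appears for integer variables in
\cite[Theorem 2.1]{sun}. The prefix $\exists\forall\exists$ was left open in
Jones' classification \cite{jones}, was conjectured to be decidable in
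\cite[Conjecture 3]{roj}, and is listed as open in \cite{sun}. To our
knowledge Theorem \ref{thm:eae} is new.

Sections \ref{sec:back}--\ref{sec:generic} prove Main Theorems 2 and 3. The
proof of Main Theorem 1 is in section \ref{sec:main} and can be read at once.
Section \ref{sec:eae} proves Theorem \ref{thm:eae}, on which none of the
earlier proofs depends.

\subsection{Curves with an Integral Point over Every $x$}
The only arithmetic behind Main Theorems 2 and 3 is the following known
result.

\begin{thm}\label{thm:ae}\mbox{}
\begin{enumerate}
\item If $P\in\Z[x,y]$ is nonzero and $\forall x\,\exists y\ P(x,y)=0$, then
$P(x,p(x))\equiv0$ for some $p\in\Q[x]$ with $\deg p\le\deg_xP$.
\item The prefix $\forall\exists$ is decidable.
\end{enumerate}
\end{thm}

\noindent
This is the qualitative content of the theorem of Jones, Schinzel and Tung
\cite{jones,schinzel,tung} quoted in \cite{roj}. There it is used to test
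candidate parameters; we use it to find them as well. We prove it in full in
section \ref{sec:ae}. The divided difference argument given there comes from
D\"orge's proof of Hilbert's Irreducibility Theorem \cite{dorge}.

\section{Geometric Background}\label{sec:back}

As in \cite{roj}, varieties may be reducible, and finitely many fibers are
disregarded in the definition of a bundle. The latter convention is the one
fixed by Example 1 and Lemma 2 of \cite{roj}; for instance, the zero set of
$vy-1$ counts there as a bundle over the $v$-axis, although its fiber over
$0$ is empty. The convention is immaterial for Main Theorem 1, where our
bundle is a product.

We use three standard facts about complex affine varieties.
\begin{enumerate}
\item[(F1)] Any two distinct points of an irreducible variety lie on an
irreducible curve in that variety \cite[\S6]{mumford}.
\item[(F2)] (Chevalley) The image of a variety under a polynomial map contains
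a dense open subset of each component of its Zariski closure.
\item[(F3)] (Nullstellensatz) If a polynomial over $\Q$ vanishes on the complex
zero set of an ideal $I$ of polynomials over $\Q$, then a power of it lies
in $I$.
\end{enumerate}

\section{The Proof of Theorem \ref{thm:ae}}\label{sec:ae}

\begin{proof}[Proof of part (1)]
By Puiseux's theorem, the real roots $y$ of $P(x,y)=0$ are given, for large
real $x$, by convergent series $y_1(x),\ldots,y_n(x)$ in descending fractional
powers of $x$. Choose $k\in\N$ greater than all the exponents that occur.
Then $y_i^{(k)}(x)\to0$ as $x\to\infty$.

Any block of $nk+1$ large consecutive integers contains $k+1$ integers
$x_0<\cdots<x_k$ at which one and the same $y_i$ takes integer values. Apply
Rolle's theorem $k$ times to the difference between $y_i$ and its
interpolating polynomial at these points. This gives $\xi\in[x_0,x_k]$ with
\[ \frac{y_i^{(k)}(\xi)}{k!}
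=\sum_{j=0}^k\frac{y_i(x_j)}{\prod_{l\ne j}(x_j-x_l)}. \]
The right side is rational, with denominator dividing $((nk)!)^k$. The left
side tends to $0$ as the block moves to infinity. So both are eventually $0$.

Some index $i$ serves for infinitely many blocks. The series $y_i^{(k)}$ then
has arbitrarily large zeros, so it vanishes identically. Hence $y_i$ is a
polynomial $p$ of degree less than $k$. It has integer values at $k+1$
integers, so $p\in\Q[x]$. Finally, $y-p(x)$ divides $P$, which gives
$\deg p\le\deg_xP$.
\end{proof}

\begin{proof}[Proof of part (2)]
We may assume $P\ne0$. Factor $P=P_0\prod_i(y-p_i(x))$ over $\Q$, where $P_0$
has no root $y\in\Q[x]$. Let $q\in\N$ be a common denominator for the
coefficients of the $p_i$, and let $x_0\in\N$ exceed all real zeros of the
nonzero $p_i$. Call $x$ {\bf covered} if some $p_i(x)$ lies in $\N$. For
integers $x\ge x_0$ this depends only on $x$ modulo $q$, so we can test
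whether all such $x$ are covered.

If they are, it remains to solve the finitely many one-variable equations
with $x<x_0$. If some $r\ge x_0$ is not covered, the sentence is false.
Indeed, otherwise we would have $\forall t\,\exists y\ P_0(r+qt,y)=0$. Part (1)
would then give a root $y=p(t)\in\Q[t]$, and $p((x-r)/q)$ would be a root of
$P_0$.
\end{proof}

\section{Deciding the Generic Cases}\label{sec:generic}

We treat both prefixes together, with $a\in\C^m$ and $m\in\{1,2\}$. The
sentence is true when $f=0$, so assume $f\ne0$. Call $a\in\N^m$ a
{\bf witness} if $\forall x\,\exists y\ f(a,x,y)=0$.

\begin{dfn}
Let $D=\deg_xf$ and $p_c(x)=c_0+c_1x+\cdots+c_Dx^D$. Let $I\subseteq\Q[a,c]$
be the ideal generated by the coefficients of $f(a,x,p_c(x))$ as a polynomial
in $x$. Let $V_f\subseteq\C^m\times\C^{D+1}$ be its zero set, and let
$\Lambda_f$ be the projection of $V_f$ to $\C^m$.
\end{dfn}

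By Theorem \ref{thm:ae}(1), {\bf every witness lies in $\Lambda_f$}. (If
$f(a,x,y)$ vanishes identically in $x$ and $y$, take $c=0$.)

\begin{lemma}\label{lem:sweep}
If an irreducible curve $C\subseteq\C^m$ meets $\Lambda_f$ in infinitely many
points, then $S_f$ contains an irreducible genus zero bundle over $C$.
\end{lemma}

\begin{proof}
The part of $V_f$ over $C$ has a component on which $a$ is nonconstant. By
(F1), it contains an irreducible curve $X$ on which $a$ is nonconstant. The
map
\[ X\times\C\longrightarrow S_f,\qquad (a,c,x)\longmapsto(a,x,p_c(x)) \]
has finite fibers, so the closure of its image is an irreducible surface $S$
lying over $C$. No fiber of $S\to C$ is all of $S$, so each has dimension at
most $1$. By (F2), all but finitely many of these fibers contain a graph
$y=p_c(x)$. Such a graph is a component isomorphic to $\C$, and so has genus
zero.
\end{proof}

\begin{proof}[Proof of Main Theorems 2 and 3]
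If $\Lambda_f$ were infinite, then by (F2) some curve $C$ would satisfy the
hypothesis of Lemma \ref{lem:sweep}. The resulting bundle is excluded by the
assumption on $f$. (When $m=1$, the curve $C$ is the $v$-axis, and an
irreducible surface in $S_f$ is a component of $S_f$.)

So $\Lambda_f$ is finite. It is stable under the automorphisms of $\C$, so
its points are algebraic. By (F3), for each coordinate $a_i$ the ideal $I$
contains a nonzero polynomial in $a_i$ alone. Enumerate $I$ until such
polynomials appear. Their positive integer roots give a finite list
containing every witness. Test each entry by Theorem \ref{thm:ae}(2).
\end{proof}

\begin{rem}
The algorithm works whenever $\Lambda_f$ is finite, a condition that can be
tested by eliminating $c$ from $I$. This covers strictly more inputs than
Main Theorems 2 and 3 do. For $f=y^2-x-v$, every fiber has genus zero, yet
$\Lambda_f$ is empty.
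\end{rem}

\section{The Proof of Main Theorem 1}\label{sec:main}

Given any $f\in\Z[u,v,x,y]$, put $F=(y+1)f$. Then $S_F$ contains the plane
\[ \{(u,v,x,y)\in\C^4 \mid u=v,\ y=-1\}. \]
This plane lies over the line $u=v$, which has infinitely many points in
$\N^2$, and every fiber is a line. So $F\in\mathcal B$.

Since $F$ and $f$ have the same zeros in $\N^4$, their sentences have the same
truth value. An algorithm as in (2) would therefore decide
$\exists\exists\forall\exists$ for every $f$, contradicting the MR Theorem.

Finally, if $f\in\Z[u,v,y]$, then the sentence for $F\in\mathcal B$ says
exactly that $f$ has a zero in $\N^3$. \qed

\begin{rem}
The argument in \cite{roj} shows along the way that (1) would make
$\exists\exists\forall\exists$ decidable {\bf outside} $\mathcal B$. This too
follows from section \ref{sec:generic}. Eliminate $c$ from $I$ to get
equations $g_1,\ldots,g_s\in\Z[u,v]$ for the closure $\overline{\Lambda_f}$.
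Suppose $\overline{\Lambda_f}\cap\N^2$ is infinite. By (F2), Lemma
\ref{lem:sweep} then applies to a curve with infinitely many points in $\N^2$:
a component of $\overline{\Lambda_f}$, or a suitable line $u=u_0\in\N$ if
$\overline{\Lambda_f}=\C^2$. So $f\in\mathcal B$. For $f\notin\mathcal B$,
therefore, $\biggy(g_1^2+\cdots+g_s^2)$ is a finite bound on the coordinates
of all witnesses, and Theorem \ref{thm:ae}(2) tests the candidates.
\end{rem}

\section{The Proof of Theorem \ref{thm:eae}}\label{sec:eae}

We start from the theorem of Davis, Putnam, Robinson and Matiyasevich.

\begin{dprm}[\cite{mat}]
No algorithm decides whether a given nonconstant
$G\in\Z[z_1,\ldots,z_n]$, with $n$ arbitrary, has a zero in $\Z^n$.
\end{dprm}

Following \cite{mr74}, we store $z_1,\ldots,z_n$ as widely spaced digits of an
integer $w$ in a large base $u$, and test the digits by asking that certain
intervals contain no integer. The new step is to merge $u$ and $w$ into one
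integer $v$ close to $u^K$. Fractional powers of $v$ then approximate the
monomials $w^ru^{-j}$ modulo $1$. The radicals are removed by multiplying
conjugates, a device used for square roots in \cite{mr75} and \cite{sun26}.

Fix $G=\sum_\alpha g_\alpha z^\alpha$ of degree $d\ge1$, in multi-index
notation. Put
\[ b=d+1,\qquad e_0=-2,\qquad e_i=b^i\ \ (1\le i\le n),\qquad
e\cdot\alpha=\sum_{i=1}^ne_i\alpha_i. \]
Choose a prime $K>(d+2)(e_n+1)$ and put $L=K!$. We write $\theta=v^{1/K}>0$,
and $\|\cdot\|$ for the distance to the nearest integer. Unless marked $O_z$,
implied constants depend only on $G$. They come from Taylor's formula and from
explicit finite sums, so they can be computed from $G$. Likewise, {\bf large}
means beyond a bound computable from $G$.

For $0\le r\le d$ and $0<j<K$ define
\[ P_{r,j}(t)=L^r\binom{r-j/K}{r}^{-1}t^{rK-j}. \]
The binomial coefficient is nonzero because $j/K\notin\Z$.

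\begin{lemma}\label{lem:binom}
One can compute polynomials $Q_{r,j}$ over $\Q$, with $Q_{1,j}$ over $\Z$,
such that if $u$ is large, $w=O(u^{e_n+1})$ and $v=u^K+w/L$, then
\[ P_{r,j}(\theta)=Q_{r,j}(u,w)+w^ru^{-j}+O(u^{-e_n-2}). \]
\end{lemma}

\begin{proof}
Taylor's formula for $(u^K+w/L)^{r-j/K}$ gives
\[ \theta^{rK-j}=\sum_{s=0}^r\binom{r-j/K}{s}\frac{w^s}{L^s}\,u^{(r-s)K-j}
+O\bigl(|w|^{r+1}u^{-K-j}\bigr). \]
After scaling, the terms with $s<r$ form the polynomial $Q_{r,j}$, and the term
with $s=r$ is $w^ru^{-j}$. The error is $O(u^{-e_n-2})$ by the choice of $K$.
Lastly, $Q_{1,j}=\frac{LK}{K-j}u^{K-j}$, and $K-j$ divides $L$.
\end{proof}

For $|\alpha|\le d$ put $h_\alpha=g_\alpha\,\alpha!/|\alpha|!$ and
$j_\alpha=b+e\cdot\alpha$. The $j_\alpha$ lie strictly between $0$ and $K$,
and they are distinct by the uniqueness of base $b$ expansions. Choose
$M\in\N$ so that all $Mh_\alpha$, and all coefficients of all
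$Mh_\alpha Q_{|\alpha|,j_\alpha}$, are integers. Define Laurent polynomials in
$t$ by
\begin{align*}
A_0&=t, & \eps_0&=t^{e_n+2-K},\\
A_i&=P_{1,e_i}, & \eps_i&=t^{e_{i-1}+1-e_i}\qquad(1\le i\le n),\\
A_{n+1}&=M\sum_\alpha h_\alpha P_{|\alpha|,j_\alpha}, &
\eps_{n+1}&=\tfrac12t^{-b}.
\end{align*}
Each $\eps_i$ has negative exponent. Call $v\in\N$ {\bf good} if
$\|A_i(\theta)\|<\eps_i(\theta)$ for $0\le i\le n+1$.

\begin{lemma}\label{lem:good}
If $G$ has an integer zero, then infinitely many $v$ are good. If some large
$v$ is good, then $G$ has an integer zero.
\end{lemma}

\begin{proof}
Let $u$ and $w$ be integers as in Lemma \ref{lem:binom}. That lemma gives
\begin{equation}\label{eq:digit}
A_i(\theta)\equiv wu^{-e_i}+O(u^{-e_n-2})\pmod1\qquad(1\le i\le n).
\end{equation}
If moreover $w=\sum_{i=1}^nz_iu^{e_i}$ with integers $z_i=O(u)$, then
\begin{equation}\label{eq:test}
A_{n+1}(\theta)\equiv MG(z)u^{-b}+O(u^{-b-1})\pmod1.
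\end{equation}
To see this, apply Lemma \ref{lem:binom}, whose error is $O(u^{-b-1})$, and
expand
\[ Mh_\alpha w^{|\alpha|}u^{-j_\alpha}
=\sum_{|\beta|=|\alpha|}Mh_\alpha\frac{|\beta|!}{\beta!}\,
z^\beta u^{e\cdot\beta-e\cdot\alpha-b}. \]
Every exponent of $u$ here is a multiple of $b$. Terms with nonnegative
exponent are integers. The exponent $-b$ occurs only for $\beta=\alpha$, where
the term is $Mg_\alpha z^\alpha u^{-b}$. The remaining terms are
$O(u^{d-2b})=O(u^{-b-1})$.

Now suppose $G(z)=0$. Let $u\to\infty$ through multiples of $L$, and put
$w=\sum_{i=1}^nz_iu^{e_i}$ and $v=u^K+w/L$, which eventually lies in $\N$. Then
$\theta-u=O_z(u^{e_n+1-K})$, and for $1\le i\le n$ we have, modulo $1$,
\[ wu^{-e_i}\equiv\sum_{1\le l<i}z_lu^{e_l-e_i}=O_z(u^{e_{i-1}-e_i}). \]
With \eqref{eq:digit} and \eqref{eq:test}, this gives
$\|A_i(\theta)\|=O_z(\eps_i(\theta)/u)$ for $0\le i\le n+1$. So $v$ is
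eventually good.

Conversely, let $v$ be large and good. Let $u$ be the integer nearest to
$\theta$, and put $w=L(v-u^K)$. The condition on $A_0$ gives
$w=O(u^{K-1}\eps_0(\theta))=O(u^{e_n+1})$, so \eqref{eq:digit} applies. For
$1\le i\le n$ let $\rho_i$ be a residue of $w$ modulo $u^{e_i}$ of least
absolute value, and let $\rho_{n+1}=w$. By \eqref{eq:digit} and the bound on
$w$,
\[ \rho_i=O(u^{e_{i-1}+1})\qquad(1\le i\le n+1). \]
In particular $\rho_1=O(1/u)$, so $\rho_1=0$. The numbers
$z_i=(\rho_{i+1}-\rho_i)/u^{e_i}$ are thus integers of size $O(u)$ with
$w=\sum_{i=1}^nz_iu^{e_i}$, and \eqref{eq:test} applies. Its right side is
$O(1/u)$, since $G(z)=O(u^d)$. The absolute value of that side therefore
equals $\|A_{n+1}(\theta)\|$, which is less than $\frac12\theta^{-b}$. Hence
$|MG(z)|<\frac12+O(1/u)$, and $G(z)=0$.
\end{proof}

\begin{lemma}\label{lem:norm}
One can compute $W\in\Z[v,x]$ such that a large $v$ is good if and only if
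$W(v,x)>0$ for all $x\in\N$.
\end{lemma}

\begin{proof}
Put $B_i=A_i+(i+1)t^{bK}$ and
\[ E_i^-=B_i+\eps_i,\qquad E_i^+=B_i+1-\eps_i,\qquad
H(t,x)=\prod_{i=0}^{n+1}(x-E_i^-)(x-E_i^+). \]
We have $A_i(\theta)=O(v^d)$, while $\theta^{bK}$ is the integer $v^{d+1}$.
So for large $v$ the intervals $[E_i^-(\theta),E_i^+(\theta)]$ are nonempty,
disjoint, and contained in $(0,\infty)$. The $i$-th contains an integer exactly
when $\|A_i(\theta)\|\ge\eps_i(\theta)$. Hence $v$ is good if and only if
$H(\theta,x)>0$ for all $x\in\N$.

The product $\prod_{\zeta^K=1}H(\zeta t,x)$ has rational coefficients and is
unchanged when $t$ is multiplied by a $K$-th root of unity. So it lies in
$\Q[t^K,t^{-K},x]$. Replace $t^K$ by $v$, and multiply by a power of $v$ and a
positive integer, to obtain $W\in\Z[v,x]$.

It remains to show that $W(v,x)$ and $H(\theta,x)$ have the same sign for large
$v$ and real $x$. Since $K$ is odd, the factors $H(\zeta\theta,x)$ with
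$\zeta\ne1$ fall into complex conjugate pairs, so it suffices that they do not
vanish. Each $A_i$ has a nonzero term whose exponent $k$ is positive and not
divisible by $K$. For $A_{n+1}$ this holds because $G$ is nonconstant and the
$j_\alpha$ are distinct modulo $K$. That term survives in $E_i^\pm$, and
$\zeta^k$ is not real. So the imaginary part of $E_i^\pm(\zeta\theta)$ is an
explicit nonzero Laurent polynomial in $\theta$. It is nonzero for large $v$,
and then $H(\zeta\theta,x)\ne0$ for every real $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eae}]
Compute $v_0$ such that every $v>v_0$ is large in the sense of Lemmas
\ref{lem:good} and \ref{lem:norm}. Then $G$ has an integer zero if and only if
$\exists v\,\forall x\ W(v+v_0,x)>0$. The DPRM Theorem gives the first
assertion. The second follows because an integer is positive exactly when it
equals some $y\in\N$.
\end{proof}

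\section{Conclusion}

Regard $f=y-W(v,x)$ as a polynomial in $u,v,x,y$. Then $S_f$ is isomorphic to
$\C^3$, and each of its fibers over the $(u,v)$-plane is the graph of a
polynomial. So $f\in\mathcal B$, and Theorem \ref{thm:eae} shows that statement
(2) remains false when $S_f$ is required to be smooth and irreducible.

The dichotomy of \cite{roj} thus places no constraint on the computability of
$\biggy$. Our results do not address the sharper Conjecture 2 of that paper,
in which the problem in (2) is replaced by Hilbert's Tenth Problem in three
variables. Theorem \ref{thm:eae} does refute the part of its Conjecture 3 that
concerns $\exists\forall\exists$.

\end{document}
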